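\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bI}{\mathbb I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sL}{\mathsf L}
\newcommand{\git}{/\!\!/}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
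\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[QK theory of GIT quotients]{Quantum K theory of GIT quotients, Wilson line operators, and Coulomb branch presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Coulomb branch presentation for the equivariant quantum K ring, small or big, of a smooth projective quotient $V\git G$ of a vector space by a connected reductive group. The relations are the vacuum equations of the twisted superpotential, corrected by a series of dilogarithms. For the small ring the coefficients of this series are integers, computed by an explicit recursion. The correction cannot be omitted: the quantum K ring of the plane blown up at a point is not isomorphic to the uncorrected Coulomb branch ring. We also prove Whitney presentations for the big quantum K ring of a Grassmannian, and for zero loci in Grassmannians. In an explicit range, which includes the odd symplectic Grassmannians, the latter need no correction.
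\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Three-dimensional gauge theory predicts that the quantum K ring of a GIT quotient $V\git G$ is cut out by the vacuum equations of a twisted superpotential; see \cite[\S 9]{GMSZ}. Gu, Mihalcea, Sharpe and Zou proved this for Grassmannians. The goal of this paper is to decide what happens for general $G$ and $V$. The prediction fails in its literal form, and it becomes true once the superpotential is corrected.

Let $0\to\cS\to\C^n\to\cQ\to0$ be the tautological sequence on $\Gr(k;n)$. We write $Q$ for Novikov variables and keep $q$ for the loop parameter. The main theorem of \cite{GMSZ} presents the small ring $\QK_T(\Gr(k;n))$ by the Whitney relations
\begin{equation}\label{E:GMSZ}
\lambda_y(\cS)\star\lambda_y(\cQ)=\lambda_y(\C^n)-\frac{Q}{1-Q}\,y^{n-k}(\lambda_y(\cS)-1)\star\det\cQ,
\end{equation}
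and also by symmetrizing the Coulomb branch equations
\[ \prod_{i=1}^n(1-X_a/T_i)=(-1)^{k-1}Q\,X_a^k/(X_1\cdots X_k),\qquad 1\le a\le k. \]
Here $X_a$ and $T_i$ are the K-theoretic Chern roots of $\cS$ and $\C^n$.

Now let $G$ be a connected reductive group with maximal torus $H$, cocharacter lattice $N$ and Weyl group $\cW$. Let $T$ be another torus, $V$ a representation of $G\times T$, and $\theta$ a character of $G$. We assume:
\begin{itemize}
\item[(A1)] the $\theta$-semistable locus $V^{ss}$ is nonempty, and $G$ acts freely on it;
\item[(A2)] some central cocharacter $c_0$ of $G$ has positive weights on $V$.
\end{itemize}
Then $Y=V\git G$ is smooth and projective. Examples are smooth projective toric varieties, quiver flag varieties, and moduli of representations of acyclic quivers with coprime data. Nothing is assumed about the abelian quotient $V\git H$.

Write $x^\chi$ for the class of the character $-\chi$ of $H\times T$. The ring $R=\Rep(G\times T)$ of \emph{Wilson line operators} consists of the $\cW$-invariant Laurent polynomials in $x$, and it surjects onto $\K_T(Y)$ by the Kirwan map. Let $\rho$ run over the weights of $V$, with multiplicity, and $\alpha$ over the roots. For a series $\varphi=\sum n_{\beta,\chi}Q^\beta x^\chi\in R[[Q]]$ without constant term, set
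\[ W_\varphi=\sum_\rho\Li_2(x^\rho)+\frac12\sum_{\alpha>0}\bigl(\ln(-x^\alpha)\bigr)^2+\la\ln Q,\ln x\ra-\sum_{\beta,\chi}n_{\beta,\chi}\Li_2(Q^\beta x^\chi). \]
For $\varphi=0$ this is the usual superpotential. Its vacuum equations read
\begin{equation}\label{E:coulomb}
\prod_\rho(1-x^\rho)^{\la\rho,c\ra}=Q^{\bar c}\prod_{\alpha>0}(-x^\alpha)^{\la\alpha,c\ra}\prod_{\beta,\chi}(1-Q^\beta x^\chi)^{n_{\beta,\chi}\la\chi,c\ra},\qquad c\in N,
\end{equation}
where $\bar c$ is the restriction of $c$ to the characters of $G$. Put $\Delta=\prod_{\alpha>0}(1-x^\alpha)$. Let $J_\varphi$ be the ideal of those $f\in R[[Q]]$ for which $\Delta f$ vanishes modulo \eqref{E:coulomb}; the precise definition is in \S\ref{sec:coulomb}. Our main result is the following.

\begin{thm}[Coulomb branch presentation]\label{thm:intro1}
There is a series $\varphi$ with integer coefficients such that the Kirwan map deforms to an isomorphism
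\[ R[[Q]]/J_\varphi\;\simeq\;\QK_T(V\git G). \]
The same holds for the big quantum K ring, with $\varphi$ depending on the bulk parameters. Conversely, for every $\varphi$ the ring $R[[Q]]/J_\varphi$ is the permutation-equivariant quantum K ring of $V\git G$ at some bulk point.
\end{thm}

The series $\varphi$ is computed by the recursion \eqref{E:normalize}. It vanishes for Grassmannians, where we recover the theorem of \cite{GMSZ}. One would like it to vanish always, at least for Fano varieties. This is false, even if one asks only for an abstract isomorphism.

\begin{thm}\label{thm:intro2}
Let $Y$ be the blow-up of $\bP^2$ at a point, with its standard toric presentation. Then $\QK(Y)$ and the uncorrected ring $R[[Q]]/J_0$ are not isomorphic as $\Z[[Q_1,Q_2]]$-algebras, nor after extending scalars to $\C[[Q_1,Q_2]]$.
\end{thm}

We have no closed formula for $\varphi$ in general. We do obtain closed formulae for the big ring of the Grassmannian (\S\ref{sec:exGr}), and for many varieties which are not homogeneous. Let $\cE$ be a sum of Schur bundles of $\cS^*$. The Chern roots of $\cE^*$ are monomials $x^\sigma$ in the $X_a$, with exponents $\sigma_a\ge0$; put $|\sigma|=\sum_a\sigma_a$.

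\begin{thm}[Whitney presentation]\label{thm:intro3}
Let $X\subset\Gr(k;n)$ be the zero locus of a section of $\cE$, satisfying the hypotheses of \S\ref{sec:zero} and condition {\rm(H)} of \S\ref{sec:whitney}. Assume that $\frac1k\sum_\sigma|\sigma|^2\le n-k-1$, or that $\cE=\wedge^2\cS^*$ and $n\ge2k$. Then the classes restricted from $\Gr(k;n)$ span a subring of $\QK_T(X)$, with rational coefficients, generated by the $\wedge^i\cS$ and $(\det\cS)^{-1}$. A polynomial $f$ in these generators vanishes if and only if $\lambda_{-1}(\cE^*)f$ lies in the ideal obtained by eliminating the variables $\tilde e_j$ from
\[ \lambda_y(\cS)\cdot\sum_{j=0}^{n-k}\tilde e_jy^j=\lambda_y(\C^n)+Q\,y^{n-k}\,\frac{\det\C^n}{\det\cS}\,C(y). \]
Here $C(y)$ has degree at most $k$, $C(0)=0$, and $C(-1/X_a)=\prod_\sigma(1-x^\sigma)^{\sigma_a}$.
\end{thm}

For odd symplectic Grassmannians the subring is the whole ring (\S\ref{sec:exzero}).

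Earlier extensions of \cite{GMSZ} mostly concern homogeneous spaces. Huq-Kuruvilla \cite{HK1} proved the Whitney presentation for partial flag varieties of type A. Toda-type presentations in type A are in \cite{MNS,AHMOX}, and for full flag varieties of the other classical types in \cite{KN,Toda}. The Lagrangian Grassmannian is treated physically in \cite{GMSZ2}. Beyond these, Huq-Kuruvilla \cite{HK2} found relations for complete intersections in projective space. Gonz\'alez and Woodward \cite{GW} constructed a quantum Kirwan map, and presented the quantum K ring of a toric quotient at one bulk point, determined by the GIT data. That gauge theory computes quantum K theory at a nonzero input was observed by Jockers and Mayr \cite{JM}.

Our proof rests on two external results: the wall-crossing theorem of Zhang and Zhou \cite{ZZ}, and Givental's description of the range of the $J$-function \cite{Giv}. We deform the $I$-function by the operator of Givental's explicit reconstruction \cite[VIII]{Giv}, which was adapted to Grassmannians and flag varieties in \cite{GY,Yan}; the cohomological model is the big $I$-function of \cite{CK}. We realize this deformation through other GIT presentations of the same variety. As in Iritani's work on toric quantum cohomology \cite{Iri}, the derivative of the mirror map is then a ring homomorphism. The main step is to find its kernel (\S\ref{sec:coulomb}). For this we move a rational cocharacter in directions that increase $\theta$, and use (A1) to show that it can only stop at lattice points. Indexing monomials by real cocharacters is an idea from the theory of Coulomb branch algebras \cite{Webster}.

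\section{Preliminaries on equivariant K theory of quotients}

\subsection{The Kirwan map}
Put $A=\Rep(H\times T)$. For $d\in N$, let $V^{d\ge0}$ be the sum of the weight spaces with $\la\rho,d\ra\ge0$, and define $V^{d\le0}$ similarly. Our sign convention is that $v$ is unstable if and only if its orbit meets some $V^{d\ge0}$ with $\la\theta,d\ra<0$. The $R$-linear map
\[ \Ind:A\to R,\qquad \Ind(g)=\sum_{w\in\cW}w(g/\Delta), \]
is the push-forward along a flag variety $G/B$. Changing $B$ multiplies $g$ by a unit.

The Kirwan map $R\to\K_T(Y)$ is onto by excision. The same is true for $Y\times Y$, so the class of the diagonal is a sum of external products. Hence $\K_T(Y)$ is a finitely generated projective $\K_T(pt)$-module with perfect Euler pairing \cite[Thm.~5.6.1]{CG}, and it agrees with topological K theory. In particular it is a free abelian group.

For $\lambda\in N$ put $k_\lambda=\prod_{\la\rho,\lambda\ra>0}(1-x^\rho)$. The next lemma does not use (A1) or (A2).

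\begin{lemma}\label{lem:kernel}
The kernel of $R\to\K_{G\times T}(V^{ss})$ is contained in the span of the elements $\Ind(gk_\lambda)$ with $g\in A$ and $\la\theta,\lambda\ra>0$.
\end{lemma}
\begin{proof}
The kernel is the image of the K group of coherent sheaves on the unstable locus. This locus has finitely many Kempf--Hesselink strata $S_\lambda=G\times_{P}U_\lambda$; see \cite{Kempf,Hoskins}. Here $\la\theta,\lambda\ra>0$, the parabolic subgroup $P$ preserves $V^{\lambda\le0}$, and $U_\lambda=S_\lambda\cap V^{\lambda\le0}$ is open in $V^{\lambda\le0}$. Choose a Borel subgroup with $H\subset B\subset P$. The proper map $G\times_BV^{\lambda\le0}\to\overline{S_\lambda}$ is a $P/B$-bundle over $S_\lambda$, so every class on $S_\lambda$ is the restriction of a push-forward. By induction on the strata, these push-forwards span the K group of the unstable locus. The K group of $G\times_BV^{\lambda\le0}$ is $A$. By the Koszul resolution, its image in $R$ is $\Ind(Ak_\lambda)$.
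\end{proof}

For $\xi\in N_\Q$, define $\Delta_\xi$ and $k_{\lambda,\xi}$ like $\Delta$ and $k_\lambda$, but using only the roots and weights which are integral on $\xi$.

\begin{lemma}\label{lem:fixed}
If $\xi\notin N$, then $\Delta_\xi$ lies in the ideal of $A$ generated by the $k_{\lambda,\xi}$ with $\la\theta,\lambda\ra>0$.
\end{lemma}
\begin{proof}
Let $h=\exp(2\pi i\xi)\ne1$, and let $G_\xi$ be the identity component of its centralizer. The roots of $G_\xi$ and the weights of $V^h$ are those integral on $\xi$. By (A1), every $v\in V^h$ is $G$-unstable. Kempf's optimal parabolic subgroup of $v$ is canonical, so it is normalized by $h$, and thus contains $h$. A maximal torus of it through $h$ lies in $G_\xi$ and contains an optimal cocharacter \cite{Kempf}. So $v$ is $G_\xi$-unstable. By Lemma~\ref{lem:kernel} for $(G_\xi,V^h)$, the element $1$ is a sum of terms $\Ind^{G_\xi}(gk_{\lambda,\xi})$. Multiply by $\Delta_\xi$, and note that the Weyl group of $G_\xi$ permutes the $k_{\lambda,\xi}$.
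\end{proof}

\subsection{Zero loci}\label{sec:zero}
Call $d\in N$ \emph{effective} if $V^{d\ge0}$ meets $V^{ss}$. Semistable points are stable, so $\la\theta,d\ra>0$ for effective $d\neq0$, and only finitely many effective $d$ have a given degree $\la\theta,d\ra$. Let $\Gamma$ be the monoid generated by the $\bar d$ with $d$ effective. It contains the classes of all rational curves in $Y$.

Let $E$ be a representation of $G\times T$ whose weights $\sigma$ satisfy $\la\sigma,d\ra\ge0$ for all effective $d$. Let $s:V\to E$ be an equivariant polynomial map. We assume that $Z=s^{-1}(0)$ is reduced of codimension $\dim E$, and that $Z\cap V^{ss}$ is smooth and connected. Let $i:X=Z\git G\hookrightarrow Y$ be the inclusion, and put
\[ K=\K_T(X),\qquad \cA=i^*\K_T(Y)\subset K. \]
The main case is $E=0$, where $X=Y$ and $\cA=K$. If $E\ne0$, then $K$ means even topological K theory, and all groups are tensored with $\Q$. Fix a subgroup $\cN\subset R$ which maps isomorphically onto $\cA$.

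\subsection{Coefficients}
A \emph{ground ring} is either $\Lambda=\Z[[\Gamma]]$ or $\Lambda=\Lambda'[[\Gamma]]$. Here $\Lambda'=\prod_{j\ge0}\Lambda'_j$ is a completed graded algebra with $\Lambda'_0=\Q$ and with Adams operations $\Psi^k:\Lambda'_j\to\Lambda'_{kj}$. We set $\deg Q^\beta=\la\theta,\beta\ra$, and $\Psi^k$ raises $Q^\beta$, $x^\chi$ and $q$ to the power $k$. For an abelian group $M$, let $M_\Lambda$ be the completed tensor product, and $M_\fm$ the subgroup of series without constant term. For such series put
\[ \PE[a]=\exp\sum_{k\ge1}\Psi^k(a)/k . \]
In $\Lambda[\epsilon]$ we always take $\epsilon^2=0$, $\deg\epsilon=1$, and $\Psi^k\epsilon=0$ for $k\ge2$.

For a $\K_T(pt)$-module $M$, let $M(q)$ be the localization of $M[q^{\pm1}]$ at the polynomials over $\K_T(pt)$ whose extreme coefficients are units. Each $F\in M(q)$ is uniquely the sum of a Laurent polynomial $[F]_+$ and a fraction which is regular at $q=0$ and vanishes at $q=\infty$.

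We often solve equations by induction on the degree. In each case we record only the effect of a variation in its lowest degree. When $X=Y$ all our objects are defined over $\Z$ and lie in torsion-free groups, so identities may be checked over $\Q$.

\section{Quantum K theory and quasimaps}

\subsection{Definitions and notation}
For $\tau\in K_\fm$, let
\[ \la\!\la a_1,\dots,a_r\ra\!\ra_\tau=\sum_{\beta,n}Q^\beta\,\chi\Bigl(\overline{\mathcal M}_{0,r+n}(X,\beta)/S_n,\ \cO^{vir}\prod_{j\le r}\ev_j^*a_j\prod_{j>r}\ev_j^*\tau\Bigr), \]
where $S_n$ permutes the last $n$ markings. The quantum metric is $(\!(a,b)\!)=\chi(ab)+\la\!\la a,b\ra\!\ra_\tau$. The rule $(\!(a\star b,c)\!)=\la\!\la a,b,c\ra\!\ra_\tau$ makes $K_\Lambda$ a commutative ring $\QK_\tau(X)$. For $\tau=0$ it is the small ring $\QK_T(X)$. If $\Psi^k\tau=0$ for all $k\ge2$, it is the usual big ring of Givental and Lee \cite{Lee} at $\tau$.

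Let $\sum b_\mu\otimes b^\mu$ be the inverse of the Euler pairing, and $L$ the cotangent line at a marking. For $a\in K$ and $\mathbf t\in K[q^{\pm1}]_\fm$, put
\begin{align*}
\sL_\tau(a)&=a+\sum_\mu\Bigl\la\!\Bigl\la a,\frac{b_\mu}{1-qL}\Bigr\ra\!\Bigr\ra_\tau b^\mu,\\
J(\mathbf t)&=1-q+\mathbf t(q)+\sum_\mu\Bigl\la\!\Bigl\la\frac{b_\mu}{1-qL}\Bigr\ra\!\Bigr\ra_{\mathbf t(L)}b^\mu .
\end{align*}
We extend $\sL_\tau$ and $\star$ linearly over $\Lambda$ and over functions of $q$.

\begin{thm}[Givental {\cite[I, VII]{Giv}}]\label{thm:giv}
Let $\Lambda$ be a $\Q$-algebra.

(a) Over $\Lambda[\epsilon]$ we have $\sL_{\tau+\epsilon a}(b)=\sL_\tau\bigl(b+\frac{\epsilon}{1-q}\,a\star b\bigr)$.

(b) We have $J(\tau)=(1-q)\sL_\tau(1)$. Every value $J(\mathbf t)$ has the form $(1-q)\sL_\tau(p)$, with $\tau\in K_\fm$ and $p\in1+K[q^{\pm1}]_\fm$.

(c) If $X$ is a point, then $\sL_\tau$ is multiplication by $\PE[\tau/(1-q)]$.
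\end{thm}

\begin{lemma}\label{lem:unique}
The map $p\mapsto[\sL_\tau(p)]_+$ is a bijection of $K[q^{\pm1}]_\Lambda$, and it fixes $K_\Lambda$. The map $(\tau,p)\mapsto[(1-q)\sL_\tau(p)]_+$ is a bijection from $K_\fm\times(1+K[q^{\pm1}]_\fm)$ onto $1-q+K[q^{\pm1}]_\fm$.
\end{lemma}
\begin{proof}
The correlators in $\sL_\tau(a)$ are regular at $q=0$, vanish at $q=\infty$, and have positive degree. This gives the first claim. A variation $(\delta\tau,\delta p)$ changes the second map by $\delta\tau+(1-q)\delta p$ in lowest degree, and every Laurent polynomial is uniquely of this form.
\end{proof}

\subsection{Quasimaps}
A quasimap from $\bP^1$ to $X$ is a $G$-bundle with a section of the associated $Z$-bundle which is generically semistable \cite{CKM}. Let $\C^*$ act on $\bP^1$, with character $q$ on the cotangent line at $0$. Let $F_\beta$ be the locus of fixed quasimaps of class $\beta$ with no base point at $\infty$, and $\ev:F_\beta\to X$ the evaluation at $\infty$. For $f\in R$, let $f|_0$ be the fibre at $0$ of the associated virtual bundle. Define
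\[ I[f]=\sum_\beta Q^\beta\ev_*\Bigl(\frac{f|_0\cdot\cO^{vir}_{F_\beta}}{\lambda_{-1}(N^{vir,*})}\Bigr), \]
and extend linearly to a map $I:R(q)_\Lambda\to K(q)_\Lambda$. Its constant term is the Kirwan map.

\begin{thm}[Zhang--Zhou {\cite[Thm.~1.5]{ZZ}}]\label{thm:zz}
Let a reductive group act on an affine variety with local complete intersection singularities. Assume that the semistable locus is smooth, that the action on it is free, and that the quotient $X$ is projective. Then $(1-q)I[1]=J(\mathbf t)$, where $\mathbf t=[(1-q)I[1]]_+-(1-q)$.
\end{thm}

As usual in quasimap theory, the affine variety may be reducible. The $T$-equivariant forms of Theorems~\ref{thm:giv} and~\ref{thm:zz} follow from the non-equivariant ones. Indeed, one applies them in fibre classes to $X\times_T(\C^m\setminus0)^{\dim T}$, which is a quotient of the same kind, and lets $m\to\infty$. This suffices because $K$ embeds in its completion at the augmentation ideal.

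\begin{cor}\label{cor:zz}
For any such presentation of $X$, we have $I[1]=\sL_\tau(p)$ for a unique pair $(\tau,p)\in K_\fm\times(1+K[q^{\pm1}]_\fm)$.
\end{cor}

Next we recall the formula for $I$, due in essence to Webb \cite{Webb} and Wen \cite{Wen}. Define $[a]_m$, for $m\in\Z$, by $[a]_0=1$ and $[a]_m=(1-aq^m)[a]_{m-1}$. Write $g(xq^d)$ for the substitution $x^\chi\mapsto x^\chi q^{\la\chi,d\ra}$. Put
\begin{align*}
a_d&=\prod_\alpha[x^\alpha]_{\la\alpha,d\ra}\cdot\frac{\prod_\sigma[x^\sigma]_{\la\sigma,d\ra}}{\prod_\rho[x^\rho]_{\la\rho,d\ra}},\\
b_d&=\prod_{\alpha>0}(-x^\alpha)^{\la\alpha,d\ra}q^{\binom{\la\alpha,d\ra}{2}}\cdot\frac{\prod_\sigma[x^\sigma]_{\la\sigma,d\ra}}{\prod_\rho[x^\rho]_{\la\rho,d\ra}} .
\end{align*}
Let $\pi:V^{ss}/B\to Y$ be the flag bundle for which $\pi_*$ induces $\Ind$.

\begin{prop}\label{prop:I}
For $f\in R$ and $g\in A$, with sums over the effective $d$,
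\[ I[f]=i^*\sum_dQ^{\bar d}f(xq^d)\,a_d,\qquad I[\Ind g]=i^*\pi_*\sum_dQ^{\bar d}g(xq^d)\,b_d. \]
In the first formula one sums over each $\cW$-orbit before applying the Kirwan map. In particular, $I$ takes values in $\cA(q)_\Lambda$.
\end{prop}
\begin{proof}
Let first $E=0$. The bundle of a fixed quasimap is induced from $\cO(1)$ by a cocharacter $d$, unique up to $\cW$. Its invariant sections form $V^{d\ge0}$, and its equivariant automorphisms form a parabolic subgroup $P_d$. So the fixed components are the smooth varieties $(V^{d\ge0}\cap V^{ss})/P_d\subset V^{ss}/P_d$, with $d$ effective. The virtual tangent bundle is the cohomology of the bundle associated to $V-\mathfrak g$.

Consider a summand $\cO(m)$ of the bundle associated to $V$, with dual fibre $y$ at $\infty$. Its moving part contributes $1/[y]_m$ if $m\ge0$, and $1/((1-y)[y]_m)$ if $m<0$. The summands coming from $\mathfrak g$ contribute the reciprocals. The extra factors $1-x^\rho$ cancel against the class of the component in $V^{ss}/P_d$. The extra factors $1-x^\alpha$ cancel against the denominators in the Atiyah--Bott formula for $V^{ss}/P_d\to Y$. This proves the first formula.

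For general $E$, the associated bundle has no $H^1$ along the fixed locus. Its $H^0$ is a vector bundle, and the quasimaps to $X$ are the zeros of a section. The fixed part of this bundle is pulled back from $Y$ and accounts for $i^*$. The moving part gives the factors $[x^\sigma]_{\la\sigma,d\ra}$.

Finally, $[y]_m[y^{-1}]_{-m}=(-y)^mq^{\binom m2}(1-yq^m)/(1-y)$. Hence $a_d/\Delta(xq^d)=b_d/\Delta$. Since $w(a_d)=a_{wd}$, the second formula follows from the first.
\end{proof}

\section{Wilson line operators}
For $\varphi\in R_\fm$ put
\[ \Theta_\varphi=\PE\Bigl[\frac{q\,\varphi}{1-q}\Bigr]\in R(q)_\Lambda. \]
The goal of this section is to attach to $\varphi$ a bulk point $\tau$, and a ring homomorphism $R_\Lambda\to\QK_\tau(X)$.

\subsection{Other presentations of $X$}
Let $U$ be a representation of $G\times T$ of dimension $m$, and let $F=\C^m$. Consider
\[ Z'=Z\times\{(\iota,g)\in\Hom(F,U)\times U^*: g\circ\iota=0\}, \]
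with the group $G\times\mathrm{GL}(F)$ and the character $\theta\cdot\det U/\det F$. Enlarge $T$ by a factor $\C^*$ which scales $g$ by a character $\zeta^{-1}$. The second factor of $Z'$ has two generically reduced components of dimension $m^2$, so $Z'$ is a reduced complete intersection. On it $g\det\iota=0$, so the semi-invariants are those of $Z$ times powers of $\det\iota$. Thus the semistable points are those with $\iota$ invertible over $Z\cap V^{ss}$, and the quotient is again $X$.

A quasimap for this presentation is a quasimap for $Z$, together with a subsheaf $\mathcal F$ of finite colength in the bundle $\mathcal U$ associated to $U$. The section $g$ vanishes automatically. The colength is recorded by a new Novikov variable $z$, which does not occur for stable maps. Put $\mathcal T=\mathcal U/\mathcal F$. The obstruction theory acquires the tangent space $\Hom(\mathcal F,\mathcal T)$ of the Quot scheme, and the obstruction space
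\[ \zeta^{-1}H^0(\mathcal F^*/\mathcal U^*)=\bigl(\zeta H^0(\mathcal T\otimes\omega)\bigr)^*. \]
We localize on the Quot scheme. If $\mathcal U|_0$ has Chern roots $y_1,\dots,y_m$, the fixed quotients have characters $\sum_ay_a(1+q+\dots+q^{n_a-1})$. Therefore the $I$-function of $Z'$ is $I[\Xi_U]$, where
\begin{equation}\label{E:Xi}
\Xi_U=\sum_{n_1,\dots,n_m\ge0}z^{n_1+\dots+n_m}\frac{\prod_a[\zeta y_a]_{n_a}}{\prod_{a,b}\prod_{j=0}^{n_b-1}(1-q^{n_a-j}y_a/y_b)},
\end{equation}
and the $y_a$ now stand for the weights of $U$. If the construction is performed several times, the series $\Xi_U$ multiply.

The next identity is a local form of a formula of Oprea and Sinha \cite{OS}.

\begin{lemma}\label{lem:Xi}
We have $\Xi_U=\PE\bigl[z(1-q\zeta U)/(1-q)\bigr]$.
\end{lemma}
\begin{proof}
Take $X$ to be a point and $T$ the diagonal torus of $\mathrm{GL}(U)$. By Corollary~\ref{cor:zz} and Theorem~\ref{thm:giv}(c), $\Xi_U=\PE[\tau/(1-q)]\,p$. Here $\tau$ is independent of $q$, and the coefficients of $p$ are Laurent polynomials in $q$.

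Each term of \eqref{E:Xi} is regular at $q=0$. It vanishes there unless all $|n_a-n_b|\le1$. The remaining terms of a given degree in $z$ add up to the localization formula for $\chi(\cO)$ on a Grassmannian. So $\Xi_U|_{q=0}=1/(1-z)=\PE[z]$.

The degree in $q$ of a term is $-\sum_{a\ne b}\sum_{j<n_b}\max(n_a-j,0)\le0$. It is zero only if at most one $n_a$ is nonzero. So
\[ \Xi_U|_{q=\infty}=\sum_{n\geq0}(z\zeta)^n\sum_a\frac{y_a^n}{\prod_{b\ne a}(1-y_b/y_a)}=\PE[z\zeta U]. \]
Thus $p$ is regular at $0$ and $\infty$, hence independent of $q$. Evaluating at $\infty$ gives $p=\PE[z\zeta U]$, and evaluating at $0$ gives $\tau=z-z\zeta U$.
\end{proof}

\begin{prop}\label{prop:bulk}
For each $\varphi\in R_\fm$ there is a unique $\tau(\varphi)\in K_\fm$ such that $I[\Theta_\varphi]=\sL_{\tau(\varphi)}(p)$ for some $p\in1+K[q^{\pm1}]_\fm$.
\end{prop}
\begin{proof}
Fix representations $U_1,\dots,U_r$. Let $\Lambda'$ be the free $\lambda$-algebra on $a_0,\dots,a_r$, and put
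\[ \Phi=I\Bigl[\PE\Bigl[\frac{a_0+q\sum_{l\ge1}a_lU_l}{1-q}\Bigr]\Bigr]. \]
By Lemma~\ref{lem:unique} there is a unique $(\tau,p)$ with $[(1-q)(\Phi-\sL_\tau(p))]_+=0$. Its formation commutes with homomorphisms of $\lambda$-rings.

Perform the construction above $m'$ times for each $U_l$, with variables $z_{lj},\zeta_{lj}$. By Lemma~\ref{lem:Xi}, the resulting $I$-function is the image of $\Phi$ under
\[ a_0\mapsto\sum_{l,j}z_{lj},\qquad a_l\mapsto-\sum_jz_{lj}\zeta_{lj}. \]
By Corollary~\ref{cor:zz}, this homomorphism kills $\Phi-\sL_\tau(p)$. It is injective in any given degree once $m'$ is large, by the algebraic independence of power sums. So $\Phi=\sL_\tau(p)$. Up to any given degree, $\varphi$ is a specialization of some $\sum a_lU_l$, and we take $a_0=0$. Uniqueness is Lemma~\ref{lem:unique}.
\end{proof}

\subsection{The ring homomorphism}
Fix $\varphi$, put $\tau=\tau(\varphi)$, and write $\bI[f]=I[\Theta_\varphi f]$ for $f\in R[q^{\pm1}]_\Lambda$. For $f\in R_\Lambda$ define $\kappa(f)\in K_\Lambda$ by
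\[ \tau(\varphi+\epsilon f)=\tau+\epsilon\,\kappa(f). \]

\begin{thm}\label{thm:kappa}
(a) The image of $\bI$ is $\sL_\tau(\cA[q^{\pm1}]_\Lambda)$. Write $\bI[f]=\sL_\tau(p_f)$ and $v(f)=p_f|_{q=1}$.

(b) For $f\in R_\Lambda$ we have $v(f)=\kappa(f)\star v(1)$, and $v(1)$ is a unit.

(c) The map $\kappa:R_\Lambda\to\QK_\tau(X)$ is a homomorphism of $\K_T(pt)_\Lambda$-algebras. It deforms the Kirwan map, and its image is $\cA_\Lambda$.

(d) We have $\kappa(f)=0$ if and only if $\bI[f]=(1-q)\bI[g]$ for some $g$.
\end{thm}
\begin{proof}
For $f\in R_\Lambda$ we have $\Theta_{\varphi+\epsilon f}=\Theta_\varphi(1+\epsilon qf/(1-q))$. Apply Proposition~\ref{prop:bulk} over $\Lambda[\epsilon]$, and take the coefficient of $\epsilon$ using Theorem~\ref{thm:giv}(a). We get
\[ q\,\bI[f]=\sL_\tau\bigl(\kappa(f)\star p_1+(1-q)p'\bigr),\qquad p'\in K[q^{\pm1}]_\Lambda. \]
So the image of $\bI$ lies in $\sL_\tau(K[q^{\pm1}]_\Lambda)$. Since $v(1)$ has constant term $1$, part (b) follows.

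Let $a\in\cA$. By induction on the degree there is $f$ with $[\bI[f]]_+=a$, and then $\bI[f]=\sL_\tau(a)$ by Lemma~\ref{lem:unique}. So $\sL_\tau(\cA[q^{\pm1}]_\Lambda)$ lies in the image of $\bI$, and hence in $\cA(q)_\Lambda$. The bijection $p\mapsto[\sL_\tau(p)]_+$ therefore restricts to a bijection of $\cA[q^{\pm1}]_\Lambda$. As $[\bI[f]]_+\in\cA[q^{\pm1}]_\Lambda$ for all $f$, this proves (a). Part (d) follows from (a) and (b).

Now apply (a) over $\Lambda[\epsilon]$, to the series $\varphi+\epsilon f$ and an element $g\in R_\Lambda$:
\[ \bI[g]+\frac{\epsilon q}{1-q}\bI[fg]=\sL_{\tau+\epsilon\kappa(f)}(p_g+\epsilon p''). \]
The coefficient of $\epsilon$ gives $v(fg)=\kappa(f)\star v(g)$. With (b), this shows that $\kappa$ is an algebra homomorphism. Choosing $g$ with $v(g)=1$ gives $\kappa(f)=v(fg)\in\cA_\Lambda$. The constant term of $\kappa$ is the Kirwan map, so $\kappa$ is onto $\cA_\Lambda$.
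\end{proof}

\begin{prop}\label{prop:normalize}
For each $\tau\in\cA_\fm$ there is a unique pair $\varphi\in\cN_\fm$, $g\in1+\cN[q^{\pm1}]_\fm$ with
\begin{equation}\label{E:normalize}
\bigl[(1-q)\,I[\Theta_\varphi g]\bigr]_+=1-q+\tau .
\end{equation}
For this pair, $\tau(\varphi)=\tau$.
\end{prop}
\begin{proof}
A variation $(\delta\varphi,\delta g)$ changes the left side by $q\,\delta\varphi+(1-q)\delta g$ in lowest degree. Every element of $\cA[q^{\pm1}]$ is uniquely of this form, which gives the pair. By Theorem~\ref{thm:kappa}(a), $I[\Theta_\varphi g]=\sL_{\tau(\varphi)}(p)$ for some $p$ with constant term $1$. Also $[(1-q)\sL_\tau(1)]_+=[J(\tau)]_+=1-q+\tau$. Now use Lemma~\ref{lem:unique}.
\end{proof}

If $X=Y$, $\tau=0$ and $\Lambda=\Z[[\Gamma]]$, the recursion takes place over $\Z$. So $\varphi$ has integer coefficients.

\section{Relations in quantum K theory}
For $c\in N$, let $\partial_c$ be the derivation with $\partial_cx^\chi=\la\chi,c\ra x^\chi$, and put
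\[ u_c=\prod_{\alpha>0}(-x^\alpha)^{\la\alpha,c\ra}\cdot\PE[-\partial_c\varphi]. \]
This is a unit of $A_\Lambda$, with $u_{c+c'}=u_cu_{c'}$ and $w(u_c)=u_{wc}$. If $\la\sigma,c\ra\ge0$ for all $\sigma$, define
\[ r_c=\prod_{\la\rho,c\ra>0}(1-x^\rho)^{\la\rho,c\ra}-Q^{\bar c}u_c\prod_{\la\rho,c\ra<0}(1-x^\rho)^{-\la\rho,c\ra}\prod_\sigma(1-x^\sigma)^{\la\sigma,c\ra}. \]
For $E=0$ and $\Lambda=\Z[[\Gamma]]$, the equation $r_c=0$ is \eqref{E:coulomb} with denominators cleared.

Since $\bar c$ need not lie in $\Gamma$, we enlarge the coefficients. Define $\widetilde M$ like $(M\otimes\Q)_\Lambda$, but allow all exponents $\beta\in\Hom(\Hom(G,\C^*),\Z)$, with only finitely many terms below any given degree. Let $\widetilde M^{\ge s}$ consist of the series whose terms have degree at least $s$. The maps $\bI$ and $\kappa$ extend by linearity and continuity.

\begin{thm}\label{thm:relations}
For $c$ as above and $g\in A$, the element $\Ind(gr_c)$ is the value at $q=1$ of an element killed by $\bI$. Hence $\kappa(\Ind(gr_c))=0$.
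\end{thm}
\begin{proof}
Put $D_c=\prod_{\la\rho,c\ra>0}\prod_{l=0}^{\la\rho,c\ra-1}(1-x^\rho q^{-l})$. Then $N_c:=b_c\,D_c(xq^c)$ lies in $A[q^{\pm1}]$. From $[y]_{m+n}=[y]_m[yq^m]_n$ we get
\begin{equation}\label{E:shift}
b_{c+d}\,D_c(xq^{c+d})=b_d\,N_c(xq^d).
\end{equation}
Suppose first that $E=0$. Then every $b_d$ has a class in $\K_T(V^{ss}/B)(q)$. This class is zero if $d$ is not effective, because it is a multiple of the Koszul class $\prod_{\la\rho,d\ra<0}(1-x^\rho)$ of $V^{d\ge0}$. For general $E$, set $b_d=0$ when $d$ is not effective. Then \eqref{E:shift} still holds in $\K_T(V^{ss}/B)(q)$ for all $d$. Indeed, if $d$ or $c+d$ is effective, it is the identity for $E=0$ multiplied by the Laurent polynomial $\prod_\sigma[x^\sigma]_{\la\sigma,c+d\ra}$. Otherwise both sides are zero.

We may therefore shift $d$ by $c$ in the second formula of Proposition~\ref{prop:I}. Since $\Theta_\varphi$ is $\cW$-invariant, this shows that $\bI$ kills
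\begin{equation}\label{E:qrel}
\Ind\Bigl(gD_c-Q^{\bar c}g(xq^c)\,N_c\,\frac{\Theta_\varphi(xq^c)}{\Theta_\varphi(x)}\Bigr).
\end{equation}
The last ratio is $\PE[q(\varphi(xq^c)-\varphi(x))/(1-q)]$. Its coefficients are Laurent polynomials in $q$, and its value at $q=1$ is $\PE[-\partial_c\varphi]$. So \eqref{E:qrel} specializes to $\Ind(gr_c)$. Now apply Theorem~\ref{thm:kappa}(d).
\end{proof}

\section{The Coulomb branch presentation}\label{sec:coulomb}
In this section $X=Y$. Put $\varpi=\prod_\rho(1-x^\rho)\in R$, and define
\[ \fB=\widetilde A[\varpi^{-1}]/\la r_c:c\in N\ra,\qquad \widetilde J=\{f\in\widetilde R:\Delta f=0\text{ in }\fB\},\qquad J_\varphi=\widetilde J\cap R_\Lambda. \]
The Weyl group acts on $\fB$. In this ring $\prod_\rho(1-x^\rho)^{\la\rho,c\ra}=Q^{\bar c}u_c$, and it suffices to impose this for $c$ in a basis of $N$.

\begin{thm}\label{thm:coulomb}
For every $\varphi\in R_\fm$, the map $\kappa$ induces an isomorphism
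\[ R_\Lambda/J_\varphi\simeq\QK_{\tau(\varphi)}(Y). \]
Any finite subset of $J_\varphi$ whose constant terms generate the kernel of the Kirwan map generates $J_\varphi$.
\end{thm}

Together with Proposition~\ref{prop:normalize}, this proves Theorem~\ref{thm:intro1}. We begin with the easy inclusion.

\begin{lemma}\label{lem:easy}
We have $\kappa(\widetilde J)=0$.
\end{lemma}
\begin{proof}
Let $f\in\widetilde J$. Then $\varpi^j\Delta f=\sum_lg_lr_{c_l}$ in $\widetilde A$, for some $j$. Applying $\Ind$ and Theorem~\ref{thm:relations} gives $\kappa(\varpi^jf)=0$, because $\Ind(\Delta)=|\cW|$. By (A2), $r_{c_0}$ is $\cW$-invariant, and it is a multiple of $\varpi$ minus the unit $Q^{\bar c_0}u_{c_0}$. As $\kappa(r_{c_0})=0$, the element $\kappa(\varpi)$ is invertible.
\end{proof}

For the converse we must lift every classical relation to $\widetilde J$. Let $\cW$ act on $\fB$ by $w\bullet b=(\Delta/w\Delta)\,w(b)$; the first factor is a monomial up to sign. Put $\Alt(b)=\sum_ww\bullet b$. On $\widetilde A$ we have $\Alt=\Delta\cdot\Ind$. Let $\mathfrak F^s$ be the image of $\Delta\widetilde R^{\ge s}$ in $\fB$, so that $\Alt(\widetilde A^{\ge s})\subset\mathfrak F^s$. For $\xi\in N_\Q$ put
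\[ E_\xi=\prod_\rho(1-x^\rho)^{\lceil\la\rho,\xi\ra\rceil}\in\fB,\qquad \mathfrak G_\xi=\Alt(\widetilde A^{\ge0}E_\xi). \]
For $c\in N$ we have
\begin{equation}\label{E:translate}
E_{\xi+c}=Q^{\bar c}u_cE_\xi .
\end{equation}

\begin{lemma}\label{lem:step}
If $\xi\notin N$, then $\mathfrak G_\xi\subset\sum_{\xi'}\mathfrak G_{\xi'}$, where the sum is over the $\xi'\in N_\Q$ with $\la\theta,\xi'\ra>\la\theta,\xi\ra$.
\end{lemma}
\begin{proof}
Let $\cW_\xi$ be generated by the reflections $s_\alpha$ with $\la\alpha,\xi\ra\in\Z$. For $w\in\cW_\xi$, the element $c_w=w\xi-\xi$ lies in the coroot lattice, so $\bar c_w=0$. By \eqref{E:translate}, $w(E_\xi)=u_{c_w}E_\xi$. The formula $w\circ g=(\Delta/w\Delta)\,u_{c_w}w(g)$ defines an action of $\cW_\xi$ on $\widetilde A^{\ge0}$, and $w\bullet(gE_\xi)=(w\circ g)E_\xi$. Hence $\Alt(gE_\xi)=\Alt(g'E_\xi)$, where $g'$ is the average of the elements $w\circ g$.

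Let $\la\alpha,\xi\ra\in\Z$. Modulo $1-x^\alpha$ we have $s_\alpha(g')\equiv g'$ and $\Delta/s_\alpha\Delta\equiv-1$. We also have $u_{\alpha^\vee}\equiv1$. Indeed, $\sum_{\alpha'>0}\la\alpha',\alpha^\vee\ra$ is even, and $\sum_{\alpha'>0}\la\alpha',\alpha^\vee\ra\alpha'\in\Z\alpha$, as one sees by pairing $\alpha'$ with $\pm s_\alpha\alpha'$. Moreover $\partial_{\alpha^\vee}\varphi$ is a series in differences $x^\chi-x^{s_\alpha\chi}$, since $\varphi$ is invariant. Therefore $g'=s_\alpha\circ g'\equiv-g'$, and $1-x^\alpha$ divides $g'$. These factors are pairwise coprime in $A\otimes\Q$, so $\Delta_\xi$ divides $g'$.

By Lemma~\ref{lem:fixed}, $g'$ is an $\widetilde A^{\ge0}$-linear combination of elements $k_{\lambda,\xi}$ with $\la\theta,\lambda\ra>0$. Finally, $k_{\lambda,\xi}E_\xi=E_{\xi+\eta\lambda}$ for small rational $\eta>0$.
\end{proof}

\begin{prop}\label{prop:walk}
For all $\xi\in N_\Q$ we have $\mathfrak G_\xi\subset\mathfrak F^{\la\theta,\xi\ra}$.
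\end{prop}
\begin{proof}
By (A1), the weights $\rho$ span the dual of $N_\Q$, and $\theta$ is a non-negative combination of them. So $\theta$ attains its maximum on the polyhedron
\[ \{\xi':\la\rho,\xi'\ra\le\lceil\la\rho,\xi\ra\rceil\text{ for all }\rho\} \]
at a vertex $\xi^+$. Then $\la\theta,\xi^+\ra\ge\la\theta,\xi\ra$, and $\mathfrak G_\xi\subset\mathfrak G_{\xi^+}$ because $E_\xi\in A\,E_{\xi^+}$. There is an integer $M$, independent of $\xi$, such that $\xi^+\in\frac1MN$.

Let $S(j)$ be the statement that $\mathfrak G_\xi\subset\mathfrak F^{\la\theta,\xi\ra-j/M}$ for all $\xi$. By (A2), $N$ has a bounded fundamental domain on which all the weights are non-negative. For $\xi$ in this domain, $E_\xi\in A$. Hence \eqref{E:translate} proves $S(j)$ for large $j$.

Assume $S(j)$ with $j\ge1$. To prove $S(j-1)$ we may suppose that $\xi\in\frac1MN$. If $\xi\in N$, then $E_\xi=Q^{\bar\xi}u_\xi$ and we are done. Otherwise apply Lemma~\ref{lem:step}, and replace each $\xi'$ by $(\xi')^+$. This lies in $\frac1MN$, so $\la\theta,(\xi')^+\ra\ge\la\theta,\xi\ra+1/M$, and $S(j)$ gives the claim. By descending induction, $S(0)$ holds.
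\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coulomb}]
Let $\la\theta,\lambda\ra>0$. For small $\eta>0$ we have $E_{\eta\lambda}=k_\lambda$. Degrees are integers, so Proposition~\ref{prop:walk} gives $\Ind(gk_\lambda)\in\widetilde J+\widetilde R^{\ge1}$ for all $g\in A$. Let $f_1,\dots,f_r$ generate the kernel of the Kirwan map. By Lemma~\ref{lem:kernel} there are $\tilde f_l\in\widetilde J$ with $\tilde f_l-f_l\in\widetilde R^{\ge1}$. They are killed by $\kappa$, by Lemma~\ref{lem:easy}.

Suppose that $\kappa(f)=0$. The coefficients of the lowest degree part of $f$ lie in the kernel of the Kirwan map. Subtracting a combination of the $\tilde f_l$ raises the degree and keeps us in $\ker\kappa$. In the limit, $f=\sum_lh_l\tilde f_l$ with $h_l\in\widetilde R$, so $f\in\widetilde J$. Thus $\ker\kappa=J_\varphi$, and $\kappa$ is onto by Theorem~\ref{thm:kappa}(c). The same approximation, carried out in $R_\Lambda$, proves the last assertion.
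\end{proof}

\section{The QK Whitney presentation}\label{sec:whitney}
Let $Y=\Gr(k;n)$ with $0<k<n$, so that $G=\mathrm{GL}_k$ and $V=\Hom(\C^k,\C^n)$. The $x^\rho$ are the $X_a/T_i$. We choose the basis $\varepsilon_a$ of $N$ so that $X_a(xq^d)=X_aq^{d_a}$, and then $d$ is effective exactly when all $d_a\ge0$. Let $E$ define a sum $\cE$ of Schur bundles of $\cS^*$, and put $\Eu=\prod_\sigma(1-x^\sigma)\in R$. We assume:
\begin{itemize}
\item[(H)] the map $i_*:\cA\to\K_T(Y)$ is injective.
\end{itemize}
By the projection formula this holds if $\cA=K$. By the Lefschetz theorems it holds if $T$ is trivial and $\cE$ is a sum of ample line bundles.

Fix $\varphi\in R_\fm$ and put $y_a=-1/X_a$. The elements of $A$ symmetric in $X_2,\dots,X_k$ form a free $R$-module with basis $y_1,\dots,y_1^k$. So there is a unique $C(y)\in R_\Lambda[y]$ of degree at most $k$ with
\[ C(0)=0,\qquad C(y_a)=\prod_\sigma(1-x^\sigma)^{\sigma_a}\cdot\PE[-X_a\partial\varphi/\partial X_a]. \]
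Consider the \emph{Whitney relation}
\begin{equation}\label{E:whitney}
\prod_{a=1}^k(1+yX_a)\cdot\sum_{j=0}^{n-k}\tilde e_jy^j=\prod_{i=1}^n(1+yT_i)+Q\,y^{n-k}\frac{T_1\cdots T_n}{X_1\cdots X_k}\,C(y).
\end{equation}
The coefficients of $y^j$ with $j\le n-k$ force $\tilde e_j=\sum_l(-1)^lh_l(X)e_{j-l}(T)$. With these values, the right side minus the left side is $y^{n-k+1}\sum_{j=0}^{k-1}\gamma_jy^j$, for certain $\gamma_j\in R_\Lambda$. Let $\widehat J=\la\gamma_0,\dots,\gamma_{k-1}\ra$. The constant terms of the $\gamma_j$ generate the kernel of $R\to\K_T(Y)$, by the classical Whitney presentation \cite[\S8]{GMSZ}.

\begin{thm}\label{thm:whitney}
The subring $\cA_\Lambda$ of $\QK_{\tau(\varphi)}(X)$ is isomorphic, via $\kappa$, to
\[ R_\Lambda/\{f:\Eu\cdot f\in\widehat J\}. \]
In particular $\QK_{\tau(\varphi)}(\Gr(k;n))\simeq R_\Lambda/\widehat J$.
\end{thm}
\begin{proof}
Setting $y=y_a$ in \eqref{E:whitney} shows that $r_{\varepsilon_a}$ is a monomial times $\pm\sum_j\gamma_jy_a^j$. So $\Ind(gr_{\varepsilon_a})\in\widehat J$ for all $g\in A$. Conversely, the sums
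\[ \sum_a\frac{y_a^l\sum_j\gamma_jy_a^j}{\prod_{b\ne a}(y_a-y_b)},\qquad 0\le l<k, \]
have the form $\Ind(gr_{\varepsilon_1})$, and they are unitriangular combinations of the $\gamma_j$. Thus $\widehat J$ is spanned by the elements $\Ind(gr_{\varepsilon_a})$.

Define $\bI^\vee:R[q^{\pm1}]_\Lambda\to\K_T(Y)(q)_\Lambda$ by the formula for $\bI$ in Proposition~\ref{prop:I}, omitting $i^*$ and replacing $[x^\sigma]_m$ by $[x^\sigma/q]_m$. Since $(1-yq^m)[y/q]_m=(1-y)[y]_m$, we have
\begin{equation}\label{E:dual}
\bI^\vee[\Eu\cdot f]=i_*\bI[f].
\end{equation}
The proof of Theorem~\ref{thm:relations} applies to $\bI^\vee$. For $c=\varepsilon_a$ it gives elements \eqref{E:qrel} in the kernel of $\bI^\vee$, again with values $\Ind(gr_{\varepsilon_a})$ at $q=1$. Let $\mathcal J$ be the module of their convergent $\Lambda[q^{\pm1}]$-linear combinations. Their constant terms do not involve $q$, and they span the kernel of $R\to\K_T(Y)$. Let $\cN_Y\subset R$ be a complement to this kernel. By induction on the degree, $R[q^{\pm1}]_\Lambda=\mathcal J+\cN_Y[q^{\pm1}]_\Lambda$, and $\bI^\vee$ is injective on the second summand. So the sum is direct and $\ker\bI^\vee=\mathcal J$. Setting $q=1$, we get $R_\Lambda/\widehat J\simeq\K_T(Y)_\Lambda$ as $\Lambda$-modules.

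Suppose that $\kappa(f)=0$. By Theorem~\ref{thm:kappa}(d), $\bI[f-(1-q)g]=0$ for some $g$. By \eqref{E:dual}, $\Eu\cdot(f-(1-q)g)\in\mathcal J$, and so $\Eu\cdot f\in\widehat J$. Multiplication by $\Eu$ therefore induces a $\Lambda$-linear map
\[ \cA_\Lambda\simeq R_\Lambda/\ker\kappa\longrightarrow R_\Lambda/\widehat J\simeq\K_T(Y)_\Lambda. \]
Its constant term is $i_*$, so it is injective by (H).
\end{proof}

Next we give a criterion for the correction to vanish. Put $\psi(m)=m(m+1)/2$ and
\[ \delta(d)=n\sum_a\psi(d_a)-\sum_{a<b}\psi(|d_a-d_b|)-\sum_\sigma\psi(\la\sigma,d\ra). \]

\begin{prop}\label{prop:closed}
Suppose that $\delta(d)\ge\nu\sum_ad_a$ for all effective $d$, with $\nu\ge2$. Then $\tau(0)=0$. For $\varphi=0$, the map $\kappa$ sends each symmetric polynomial of degree less than $\nu$ in every $X_a$ to its classical class.

The inequality holds with $\nu=n-k+1-\frac1k\sum_\sigma|\sigma|^2$, provided this number is non-negative. For $\cE=\wedge^2\cS^*$ and $n\ge2k$ it holds with $\nu=n-2k+2$.
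\end{prop}
\begin{proof}
The function $a_d$ is regular at $q=0$ and has degree $-\delta(d)$ in $q$. So $[(1-q)I[1]]_+=1-q$, and $(\varphi,g)=(0,1)$ solves \eqref{E:normalize} for $\tau=0$. For $f$ as in the statement, the terms of $I[f]$ with $d\ne0$ are regular at $0$ and vanish at $\infty$. So $[I[f]]_+$ is the classical class of $f$. By Lemma~\ref{lem:unique} this class equals $v(f)$. In particular $v(1)=1$, and so $\kappa(f)=v(f)$.

We have $\psi(|d_a-d_b|)\le\psi(d_a)+\psi(d_b)$. By Cauchy--Schwarz, $\psi(\la\sigma,d\ra)\le|\sigma|\sum_a\sigma_a\psi(d_a)$. By symmetry, $\sum_\sigma|\sigma|\sigma_a=\frac1k\sum_\sigma|\sigma|^2$ for each $a$. These facts and $\psi(m)\ge m$ give the first bound. For the second, use $\psi(|d_a-d_b|)+\psi(d_a+d_b)\le2\psi(d_a)+2\psi(d_b)$.
\end{proof}

Under the hypotheses of Theorem~\ref{thm:intro3} we have $\nu\ge2$, so $\kappa(e_i(X))=\wedge^i\cS$. That theorem now follows from Theorem~\ref{thm:whitney} with $\varphi=0$.

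\section{Examples}

\subsection{Grassmannians}\label{sec:exGr}
Let $E=0$, so that $\nu=n-k+1$. For $\varphi=0$ we have $C(y)=1-\prod_a(1+yX_a)$ and $\kappa(\tilde e_j)=\wedge^j\cQ$. The coefficient of $y^n$ in \eqref{E:whitney} gives $\det\cS\star\det\cQ=(1-Q)\det\C^n$. Substituting this back, we recover \eqref{E:GMSZ}.

For the big ring take $\varphi=\sum_\mu t_\mu s_\mu(X)$, where $\mu$ runs over the partitions in the $k\times(n-k)$ rectangle, and $\Psi^jt_\mu=0$ for $j\ge2$. Then $\tau=\tau(\varphi)$ vanishes at $t=0$, and $\partial\tau/\partial t_\mu=\kappa(s_\mu)$. At $t=0$ these derivatives are the Schur bundles $\mathfrak S_\mu(\cS)$, which form a basis of $\K_T(\Gr(k;n))$. So the $t_\mu$ are formal coordinates on the base of the big quantum K ring. In these coordinates the ring is presented by \eqref{E:whitney}, with
\[ C(-1/X_a)=\exp\Bigl(-\sum_\mu t_\mu X_a\frac{\partial s_\mu}{\partial X_a}\Bigr). \]

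\subsection{Zero loci}\label{sec:exzero}
Let $X$ parametrize the $k$-planes isotropic for a skew form of maximal rank on $\C^n$, where $n\ge2k$ and $T$ preserves the form. Here $\cE=\wedge^2\cS^*$. For odd $n$ this is an odd symplectic Grassmannian. It is smooth, and it is a Schubert variety in the symplectic Grassmannian for $n+1$ \cite{Mihai}.

The matrices of rank $j$ in $Z$ form a set of dimension $j(n+k-j)-\binom j2$, which increases strictly for $j\le k$. So $Z$ is a reduced complete intersection. For even $n$ we have $\cA=K$ by the Borel presentation, since $\cS^\perp/\cS=\C^n-\cS-\cS^*$ in K theory. The odd case follows by restriction to the Schubert variety. Thus Theorem~\ref{thm:intro3} presents the whole ring $\QK_T(X)$, with rational coefficients, and
\[ \Eu=\prod_{a<b}(1-X_aX_b),\qquad C(-1/X_a)=\prod_{b\ne a}(1-X_aX_b). \]

Next let $X$ be a smooth complete intersection of degrees $\ell_1,\dots,\ell_r$ in $\Gr(k;n)$, with $k\sum\ell_j^2\le n-k-1$ and $T$ trivial. The unstable locus has codimension $n-k+1>r$, so the hypotheses on $Z$ hold. Here
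\[ C(y)=\bigl(1-\lambda_y(\cS)\bigr)\prod_j\bigl(1-(\det\cS)^{\ell_j}\bigr)^{\ell_j}. \]

\subsection{The blow-up of the plane}
Let $G=(\C^*)^2$ act on $\C^4$ with weights $(1,0)$, $(1,0)$, $(0,1)$, $(-1,1)$, and take $\theta=(1,2)$ and $T$ trivial. The $x^\rho$ are $X_1,X_1,X_2$ and $U=X_2/X_1$, and $\Gamma=\Z_{\ge0}^2$. By Theorem~\ref{thm:coulomb}, the ring $R_\Lambda/J_\varphi$ is free of rank $4$, with relations
\begin{equation}\label{E:F1}
(1-X_1)^2=Q_1u_1(1-U),\qquad (1-X_2)(1-U)=Q_2u_2,
\end{equation}
where $u_j=\PE[-X_j\partial\varphi/\partial X_j]$.

\begin{proof}[Proof of Theorem~\ref{thm:intro2}]
Let $\cN$ be spanned by $1,U,U^2,X_1$, and let $\varphi_0$ solve \eqref{E:normalize} for $\tau=0$. We have $a_d=1/([X_1]_{d_1}^2[X_2]_{d_2}[U]_{d_2-d_1})$. For $d=(1,0)$ and $d=(0,1)$ we find $[(1-q)a_d]_+=0$. Also
\[ [(1-q)a_{(2,0)}]_+=\Bigl[\frac{(1-q)(1-U)(1-U/q)}{(1-X_1q)^2(1-X_1q^2)^2}\Bigr]_+=-\frac{U(1-U)}{q}. \]
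Hence $\varphi_0=Q_1^2(U-U^2)$, up to terms of degree at least $3$.

Let $\varphi$ be $0$ or $\varphi_0$. Specialize $Q_1=t$ and $Q_2=st^2$, where $s\in\C[[t]]$ has constant term $-27/256$. Put $1-X_1=ta$ and $1-U=tb$. Then \eqref{E:F1} becomes
\begin{equation}\label{E:scaled}
a^2=u_1b,\qquad b(a+b-tab)=su_2 .
\end{equation}
Modulo $t$, these equations define the complete intersection $\C[a]/(a^4+a^3+27/256)$. So they define a free $\C[[t]]$-algebra of rank $4$. After inverting $t$, the specialization of $R_\Lambda/J_\varphi$ surjects onto this algebra, and so is isomorphic to it.

The quartic has exactly one multiple root, the double root $a=-3/4$. Apply Hensel's lemma to \eqref{E:scaled} and the vanishing of its Jacobian, in the unknowns $a,b,s$. It shows that there is exactly one series $s=s_\varphi(t)$ for which the specialized ring over $\C((t))$ is not reduced. Modulo $t^3$, this series depends only on $u_1,u_2$ modulo $t^3$.

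For $\varphi=0$ we have $u_1=u_2=1$. For $\varphi=\varphi_0$ we have $u_1\equiv1-t^2$ and $u_2\equiv1+t^2$ modulo $t^3$. Rescaling $(a,b)$ by $1-t^2$ turns the second system into the first, modulo $t^3$, with $s$ replaced by $su_2/u_1^2$. Therefore
\[ s_{\varphi_0}\equiv(1-3t^2)\,s_0\pmod{t^3}. \]
So the specialization $s=s_0(t)$ makes $R_\Lambda/J_0$ non-reduced, while $\QK(Y)\simeq R_\Lambda/J_{\varphi_0}$ stays reduced. The two algebras are not isomorphic.
\end{proof}

\begin{remark}
Modulo $t^3$, the series $\ln(s_\varphi(t)/s_\varphi(0))$ equals $-\frac94t+\frac{351}{128}t^2$ for $\varphi=0$, and $-\frac94t-\frac{33}{128}t^2$ for $\varphi=\varphi_0$. As a check, one can present the same surface as a divisor of type $(1,1)$ in $\bP^1\times\bP^2$. There \eqref{E:normalize} gives a different correction, $-Q_1U+Q_1^2U+\cdots$, and the corrected equations again give $-\frac94t-\frac{33}{128}t^2$.
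\end{remark}

\begin{thebibliography}{99}
\bibitem{AHMOX} K. Amini, I. Huq-Kuruvilla, L. C. Mihalcea, D. Orr, W. Xu, \emph{Toda-type presentations for the quantum K theory of partial flag varieties}, SIGMA 21 (2025), 098.
\bibitem{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{CK} I. Ciocan-Fontanine, B. Kim, \emph{Big $I$-functions}, arXiv:1401.7417.
\bibitem{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem{Giv} A. Givental, \emph{Permutation-equivariant quantum K-theory}, Parts I, VII (General theory) and VIII (Explicit reconstruction), arXiv preprints, 2015.
\bibitem{GY} A. Givental, X. Yan, \emph{Quantum K-theory of Grassmannians and non-abelian localization}, SIGMA 17 (2021), 018.
\bibitem{GW} E. Gonz\'alez, C. Woodward, \emph{Quantum Kirwan for quantum K-theory}, arXiv:1911.03520.
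\bibitem{GMSZ} W. Gu, L. C. Mihalcea, E. Sharpe, H. Zou, \emph{Quantum K theory of Grassmannians, Wilson line operators, and Schur bundles}, arXiv:2208.01091.
\bibitem{GMSZ2} W. Gu, L. C. Mihalcea, E. Sharpe, H. Zou, \emph{Quantum K theory of symplectic Grassmannians}, arXiv:2008.04909.
\bibitem{Hoskins} V. Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).
\bibitem{HK1} I. Huq-Kuruvilla, \emph{Quantum K-rings of partial flag varieties, Coulomb branches, and the Bethe Ansatz}, arXiv:2409.15575.
\bibitem{HK2} I. Huq-Kuruvilla, \emph{Relations in twisted quantum K-rings}, arXiv:2406.00916.
\bibitem{Iri} H. Iritani, \emph{A mirror construction for the big equivariant quantum cohomology of toric manifolds}, Math. Ann. 368 (2017).
\bibitem{JM} H. Jockers, P. Mayr, \emph{A 3d gauge theory/quantum K-theory correspondence}, Adv. Theor. Math. Phys. 24 (2020).
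\bibitem{Kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem{KN} T. Kouno, S. Naito, \emph{Borel-type presentation of the torus-equivariant quantum K-ring of flag manifolds of type C}, Forum Math. Sigma 13 (2025), e198.
\bibitem{Lee} Y.-P. Lee, \emph{Quantum K-theory I: Foundations}, Duke Math. J. 121 (2004).
\bibitem{MNS} T. Maeno, S. Naito, D. Sagaki, \emph{A presentation of the torus-equivariant quantum K-theory ring of flag manifolds of type A, Part I}, J. Lond. Math. Soc. 111 (2025).
\bibitem{Mihai} I. A. Mihai, \emph{Odd symplectic flag manifolds}, Transform. Groups 12 (2007).
\bibitem{OS} D. Oprea, S. Sinha, \emph{Euler characteristics of tautological bundles over Quot schemes of curves}, Adv. Math. 418 (2023).
\bibitem{Toda} \emph{$q$-difference Toda Hamiltonians and quantum K-theory}, arXiv:2612.33879.
\bibitem{Webb} R. Webb, \emph{The abelian-nonabelian correspondence for $I$-functions}, arXiv:1804.07786.
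\bibitem{Webster} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem{Wen} Y. Wen, \emph{K-theoretic $I$-function of $V\git_\theta G$ and application}, arXiv:1906.00775.
\bibitem{Yan} X. Yan, \emph{Quantum K-theory of flag varieties via non-abelian localization}, arXiv:2106.06281.
\bibitem{ZZ} M. Zhang, Y. Zhou, \emph{K-theoretic quasimap wall-crossing}, arXiv:2012.01401.
\end{thebibliography}

\end{document}
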